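\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\Oh}}
\newcommand{\ed}{\mathsf{ed}}
\newcommand{\dev}{\mathsf{dev}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\nd}[1]{\langle #1\rangle}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caB}{\mathcal{B}}

\title{Near-Optimal Pattern Matching under Metric Edit Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In pattern matching with weighted edits, we seek the fragments of a length-$n$ text that can be obtained from a length-$m$ pattern by edits of total cost at most $k$. Each edit costs at least $1$, and its cost depends on the characters involved. The fastest known algorithms take $\Ot(nk)$ time and $\Ot(n+k^4\cdot n/m)$ time, or $\Ot(n+k^{3.5}W^4\cdot n/m)$ time if the costs form an integer metric bounded by $W$ [Charalampopoulos, Kociumaka \& Wellnitz, 2025]. Closing the gap to the known lower bounds has been open.

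We close this gap for metric costs. Our algorithm takes $\Ot(n+k^3\cdot n/m)$ time for every real-valued metric, a bound that was reached for unit costs only recently [Kociumaka, 2026]. The same bound holds for arbitrary costs unless the pattern is almost periodic. We also prove that a polynomial improvement upon $n+\min\{nk,k^3\cdot n/m\}$, for any polynomial dependence of $k$ on $m$, would give a $2^{(1-\Omega(1))v}$-time satisfiability algorithm for formulas with $v$ variables and size $2^{o(v)}$.

The algorithm builds on the edit anchors that Gibney, Jin, Kociumaka, and Thankachan devised for quantum edit distance: a point of an optimal alignment can be found by inspecting only a compressible context. We show that the candidate occurrences of a pattern share these contexts, so that one preprocessing serves all of them.
\end{abstract}

\section{Introduction}

Searching a text for approximate copies of a pattern is a basic task in string processing, and edit distance is the usual way to say what \emph{approximate} means. Given a pattern $P$ of length $m$, a text $T$ of length $n\ge m$, and an integer $k\ge1$, we want the starting positions of all fragments of $T$ within distance $k$ of $P$. The dynamic program of Sellers~\cite{Sel80} takes $\Oh(nm)$ time. For unit costs, Landau and Vishkin~\cite{LV89} achieved $\Oh(nk)$ time, and Cole and Hariharan~\cite{CH02} achieved $\Oh(n+k^4\cdot n/m)$ time. The exponent of $k$ later dropped to $3.5$~\cite{CKW22}, and Kociumaka~\cite{Koc26} recently reached $\Ot(n+k^3\cdot n/m)$ time.\footnote{We write $\Ot(\cdot)$ to suppress factors polylogarithmic in $n$.}

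In applications such as sequence analysis, some edits are far more plausible than others. This is modeled by a weight function $w$ on pairs of elements of $\Sigma\cup\{\varepsilon\}$, \emph{normalized} so that $w(a,a)=0$ and $w(a,b)\ge1$ for $a\ne b$. Charalampopoulos, Kociumaka, and Wellnitz~\cite{CKW25} solved the weighted problem in $\Ot(nk)$ time and in $\Ot(n+k^4\cdot n/m)$ time. For integer metrics bounded by $W$, they obtained $\Ot(n+k^{3.5}W^4\cdot n/m)$ time. Their conditional lower bound, which is inherited from computing a single edit distance~\cite{CKW23}, is only $k^{2.5-o(1)}\cdot n/m$ for $k\le\sqrt m$. They named the gap between these bounds as their main open problem. They also asked whether the exponent $3.5$ extends to weights, and whether pattern matching can be separated from computing one distance.

We determine the complexity whenever $w$ is a metric.

\begin{theorem}[Metric costs]\label{thm:main}
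There is an algorithm that, given $P$, $T$, $k$, and oracle access to a normalized metric $w$, reports every position $y$ with $\min_{y'}\ed(P,T(y\dd y'])\le k$, along with this minimum, in $\Ot(n+k^3\cdot n/m)$ time.
\end{theorem}

This extends the range of near-linear time from $k\le m^{1/4}$ to $k\le m^{1/3}$. Call $P$ \emph{almost periodic} if fewer than $2k$ edits turn it into a substring of $Q^\infty$ for a primitive string $Q$ of length at most $m/(128k)$. Only such patterns require the triangle inequality.

\begin{theorem}[Arbitrary costs]\label{thm:aper}
If $P$ is not almost periodic, then Theorem~\ref{thm:main} holds for every normalized weight function.
\end{theorem}

Our starting point is the quantum edit distance algorithm of Gibney, Jin, Kociumaka, and Thankachan~\cite{GJKT24}. It rests on the observation that two cheap alignments can avoid each other only along a compressible fragment. Consequently, an alignment that is optimal in a sufficiently incompressible window yields an \emph{anchor}, that is, a point of a globally optimal alignment. A similar principle was found concurrently in~\cite{CKW23}, and a precursor appears in~\cite{KPS21}. We use anchors to verify a batch of candidate occurrences in amortized $\Ot(k^2)$ time each, compared to $\Ot(k^3)$ in~\cite{CKW25}.

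For almost periodic patterns, our argument has the same outline as Kociumaka's unit-cost algorithm~\cite{Koc26}. Rails, loads, and the use of a variation bound to limit switches between rails all appear there, and Lemma~\ref{lem:var} is a metric counterpart of his planar variation theorem. Unit-cost algorithms can multiply two $k\times k$ distance matrices in $\Ot(k)$ time~\cite{Tis15}, whereas with real costs one such matrix may have $\Theta(k^2)$ independent entries. After preprocessing, our algorithm therefore uses only matrix--vector products.

Our last result shows that Theorem~\ref{thm:main} and the $\Ot(nk)$-time algorithm of~\cite{CKW25} together are conditionally optimal.

\begin{theorem}[Lower bound]\label{thm:lb}
Fix $\kappa\in(\frac13,1]$ and $\epsilon>0$. Suppose that the existence of an occurrence can be decided in $\Oh(m^{\min\{3\kappa,1+\kappa\}-\epsilon})$ time whenever $n\le2m$, $k\le m^\kappa$, and $w$ is a normalized metric with $\Oh(\log m)$-bit rational values. Then, for some $\epsilon'>0$, satisfiability of De Morgan formulas with $v$ variables and $s$ leaves can be decided in $2^{(1-\epsilon')v}s^{\Oh(1)}$ time.
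\end{theorem}

Formula satisfiability was proposed as a source of hardness by Abboud, Hansen, Vassilevska Williams, and Williams~\cite{AHVW16}. The assumption that it needs $2^{(1-o(1))v}$ time for $s=2^{o(v)}$ is much weaker than SETH, and we are not aware of any extension of the announced refutation of ETH~\cite{Ope26} to such formulas. Under this assumption, Theorem~\ref{thm:lb} also gives the requested separation. For $k=\sqrt m$, pattern matching needs $m^{1.5-o(1)}$ time, while one weighted edit distance takes $\Ot(m^{1.25})$ time~\cite{CKW23}.

For non-metric costs, our results settle the range $k\ge\sqrt m$. Almost periodic patterns with $m^{1/4}<k<m^{1/2}$ remain open there. The lower bound uses fractional costs and says nothing about unit costs.

\section{Preliminaries}

We write $X(i\dd j]$ for the fragment $X[i+1]\cdots X[j]$. Characters are polynomially bounded integers. Evaluating $w$ and arithmetic on its values take constant time. A string $Q$ is \emph{primitive} if it is not a power of a shorter string; it then occurs in $QQ$ only as a prefix and as a suffix.

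\paragraph*{Alignment graphs}
The graph $G(X,Y)$ has vertices $(x,y)\in[0\dd|X|]\times[0\dd|Y|]$, where $x$ is the \emph{row}, $y$ the \emph{column}, and $y-x$ the \emph{diagonal}. Edges enter $(x,y)$ from $(x-1,y)$, $(x,y-1)$, and $(x-1,y-1)$, with costs $w(X[x],\varepsilon)$, $w(\varepsilon,Y[y])$, and $w(X[x],Y[y])$. Paths represent alignments, and $\ed(X,Y)$ is the distance from $(0,0)$ to $(|X|,|Y|)$. Edges of positive cost are \emph{edits}. A path of cost $c$ has at most $c$ edits, so it stays within $c$ diagonals of any of its vertices. By planarity, two paths that swap sides share a vertex. A \emph{band} of width $d$ consists of $d$ consecutive diagonals. An \emph{occurrence} is a path of cost at most $k$ from the top row to the bottom row of $G(P,T)$.

If $w$ is a metric, then so is $\ed$, and two further standard properties hold (see, e.g.,~\cite{Wan26}). The first is \emph{cancellation}: $\ed(UXV,UYV)=\ed(X,Y)$. For the second, let $\|X\|=\ed(X,\varepsilon)$. Along any path, the \emph{mass offset} $\|Y(0\dd y]\|-\|X(0\dd x]\|$ changes by at most the cost of the path.

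\begin{fact}\label{fct}
The following hold.
\begin{enumerate}
\item[(a)] For unit costs, the starts of all occurrences can be found in $\Ot(n+k^3\lceil n/m\rceil)$ time~\cite{Koc26}.
\item[(b)] If $n=\Oh(m)$, then these starts are covered by $\Oh(k)$ intervals of length $k$, or $P$ is almost periodic~\cite{CKW20}.
\item[(c)] For normalized costs and $|X|,|Y|=\Oh(m)$, one can test $\ed(X,Y)\le k$, and find an optimal alignment if so, in $\Ot(m+\sqrt{mk^3})\subseteq\Ot(m+k^3)$ time~\cite{CKW23}.
\item[(d)] Reversing a string of length at most $m$ increases the size of its LZ77 factorization by a factor of $\Oh(\log m)$; see~\cite{GJKT24}.
\end{enumerate}
\end{fact}

Since $\Ot(nk)$ time suffices~\cite{CKW25}, we assume that $k\le\sqrt m$ and that $m$ is large. We split $T$ into $\Oh(n/m)$ overlapping windows. Thus, in Sections~\ref{sec:few} and~\ref{sec:per}, we have $n\le2m$, only starts in $[0\dd m/4]$ matter, and the target time is $\Ot(m+k^3)$.

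\paragraph*{Monge matrices}
To keep distances finite, we add reverse edges whose cost exceeds all our thresholds, and we treat values that large as infinite. In a connected region of an alignment graph, the distances between two opposite arcs of the outer face form a Monge matrix. For an $\Oh(y)\times\Oh(y)$ region, this matrix can be built in $\Ot(y^2)$ time~\cite{Kle05}. Submatrices and $(\min,+)$-products of Monge matrices are Monge. An $a\times b$ Monge matrix can be multiplied by a vector, with minimizers, in $\Oh(a+b)$ time~\cite{AKMSW87}.

Suppose that the vertices of a band in some row carry values. To \emph{propagate} them to an earlier row means to compute, for each band vertex $u$ of that row, the minimum of the cost of a path from $u$ plus the value at its end. The minimum may range over any set of paths that includes all paths inside the band.

To \emph{prepare} a pair $(U,V)$ of strings of length $\Oh(y)$, we compute, for every dyadic square of $G(U,V)$, the distances from its top and left sides to its bottom and right sides. This takes $\Ot(y^2)$ time.

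\begin{lemma}\label{lem:tile}
Let $X$ and $Y$ be cut into $N$ pieces in total, and consider a band of width $d$. Suppose that, whenever the rectangle of two pieces meets the band, one piece is a single character or the two can be located in a prepared pair in $\Ot(1)$ time. Then we can propagate through the band in $\Ot(dN)$ time. If $|X|,|Y|=\Oh(d)$, we can also minimize over exactly the paths of a given subregion bounded by two monotone staircases.
\end{lemma}
\begin{proof}
Tile each rectangle by the maximal dyadic squares of its prepared pair, or by unit squares if one piece is a single character. A square of side $2^i$ lies within distance $2^{i+1}$ of a cut line or of the outer boundary. Near one such line, the band meets $\Oh(1+d/2^i)$ of these squares, and each has $\Oh(\min\{d,2^i\})$ band vertices on its sides. This gives $\Ot(dN)$ vertices in total. We process the rectangles in reverse grid order, and their squares in reverse quadtree order, multiplying by the submatrices indexed by band vertices. For the last claim, we treat the staircases as additional cut lines, each of which is close to $\Oh(1+d/2^i)$ squares of side $2^i$.
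\end{proof}

\section{Technical Overview}

\paragraph*{Few candidates}
Unless $P$ is almost periodic, a unit-cost search leaves $\Oh(k)$ intervals of candidate starts. We cut $P$ into blocks of $\Theta(k)$ LZ-like phrases and place an anchor at every block boundary. Each interval then reduces to propagations across single blocks, of total width $\Ot(k)$. Preprocessing all the blocks would be too slow. However, $g$ candidates force $P$ to resemble its own shift by $\Oh(m/g)$, so representatives for one stretch of that length suffice.

\paragraph*{Almost periodic patterns}
Here, occurrences mostly follow \emph{rails}, which align the periods of $P$ and $T$. Irregularities of $P$ meet those of $T$ only $\Oh(k^2)$ times, and we spend $\Ot(k)$ time on each meeting. Between meetings, the triangle inequality lets us handle all irregularities of $T$ first and all those of $P$ afterwards. This can fail only if an optimal path drifts slowly from one rail to the next. Such a drift makes the distances from the two rails differ substantially, and a variation bound shows that this is rare.

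\paragraph*{The lower bound}
We force every occurrence to skip exactly one period. It is free to choose a perturbed period of $P$, a perturbed period of $T$, and one of about $k$ routes for the skip. These choices encode an assignment, and small changes to the costs evaluate the formula on it.

\section{Verifying Few Candidate Intervals}\label{sec:few}

In this section, $w$ is any normalized weight function.

\begin{proposition}\label{prop:few}
Given $g$ intervals of the form $[tk\dd(t+1)k)$, we can find the starts of occurrences in these intervals, with their optimal costs, in $\Ot(m+k^3+gk^2)$ time.
\end{proposition}

Every occurrence is also a unit-cost occurrence, so Theorem~\ref{thm:aper} follows by Fact~\ref{fct}(a,b).

\subsection{Finding Anchors}

A fragment of $P$ is a \emph{local phrase} if it is a single character or has a copy starting between $1$ and $5k$ positions earlier. The next lemma is the compression lemma of~\cite{GJKT24}, with the distance to each copy made explicit.

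\begin{lemma}[Disjoint paths imply local compression]\label{lem:disjoint}
Consider two vertex-disjoint paths from row $x$ to row $x'$, each with at most $k$ edits, in a common band of width $5k$. Then $P(x\dd x']$ splits into at most $10k$ local phrases.
\end{lemma}
\begin{proof}
One path, $\pi$, is to the left of the other, $\pi'$, in every row. Suppose that $\pi$ matches $P[i]$ with $T[j]$ and that $i>x+5k$. Then $\pi'$ enters column $j$ in a row $i'\in[i-5k\dd i)$. Unless it does so by an edit, $P[i']=P[i]$. Consecutive positions $i$ have consecutive sources $i'$ unless an edit of $\pi$ or $\pi'$ intervenes. We make the first $5k$ characters separate phrases. Each of the at most $2k$ edits adds at most two phrases, for a total of at most $5k+1+4k$.
\end{proof}

We parse $P$ greedily into longest local phrases. This takes $\Ot(m)$ time using longest common extension queries and a search tree of the ranks of the last $5k$ suffixes. We group the phrases into \emph{blocks} of $13k$ phrases each, and the last block also takes the remainder. Let $0=x_0<\dots<x_t=m$ be the block boundaries. A suffix of a local phrase is a local phrase, so at most one greedy phrase starts within any local phrase. Hence, if $t\ge2$, Lemma~\ref{lem:disjoint} yields the following.
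\begin{quote}
$(*)$ If two paths with at most $k$ edits each cross a block in a common band of width $5k$, then they meet in an interior row of the block.
\end{quote}

\begin{lemma}\label{lem:anchor}
Suppose that we know a top-to-bottom path $\caA$ with at most $k$ edits that starts in one of the given intervals. Then that interval can be solved by propagations of total width $\Ot(k)$, each across a single block and within $\Oh(k)$ diagonals of $\caA$.
\end{lemma}
\begin{proof}
The path $\caA$ and all occurrences starting in the interval lie in a band $B$ of width $3k$. If $t=1$, one propagation suffices. Otherwise, for $0<j<t$, let $\pi_j$ be a cheapest path from row $x_{j-1}$ to row $x_{j+1}$ with both endpoints in $B$. Let $d_j$ be its cost, and let the anchor $a_j$ be one of its vertices in row $x_j$. If the interval contains an occurrence, then $d_j\le k$ and $\sum_jd_j\le2k$. We reject the interval as soon as either condition fails.

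An optimal occurrence from a given start meets $\pi_j$ inside both adjacent blocks, by $(*)$. Since $\pi_j$ is a shortest path, we can reroute the occurrence along $\pi_j$ between the two meeting points at no extra cost. It then visits $a_j$, and it is unchanged at all other block boundaries. Thus, some optimal occurrence visits all anchors. It suffices to compute the distances from the starts to $a_1$, between consecutive anchors, and from $a_{t-1}$ to the bottom row.

Let $e_j$ count the edits of $\caA$ between rows $x_{j-1}$ and $x_{j+1}$. If $e_j=0$, we take $\pi_j$ to be a part of $\caA$, and two consecutive anchors of this kind are at distance zero. This leaves $\Oh(k)$ indices. By $(*)$, the path $\pi_j$ meets $\caA$, so it stays within $d_j+e_j$ diagonals of a known vertex of $\caA$. We try half-widths $d+e_j$ for $d=1,2,4,\ldots$ until the cost found is at most $d$, and we recover $a_j$ from the minimizers. Distances between consecutive anchors are found by doubling too, and we reject if their sum exceeds $k$. The first and the last block use width $\Oh(k)$.
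\end{proof}

\subsection{Propagation in Compressible Strings}

We need two data structures. The first combines distance matrices on a grammar~\cite{HLLW13} with preprocessing a string against itself~\cite{CKW25}. The second adapts the sharing of boxes from~\cite{CKW23,BGK25}.

\begin{lemma}\label{lem:grammar}
Let $S$ be a string of length $\Oh(m)$, given as $z$ phrases that each have length at most $k$ or have an earlier occurrence. We can preprocess $S$ in $\Ot(m+zk^2)$ time for the following queries. Let $X,Y$ arise by $e=\Oh(k)$ given edits from two fragments of $S$ whose corresponding endpoints are $\Oh(k)$ apart. Then we can propagate through the $\Oh(k)$ central diagonals of $G(X,Y)$ in $\Ot((e+1)k)$ time, or build a Monge matrix for this propagation in $\Ot((e+1)k^2)$ time. If $|X|=\Oh(k)$, the staircase variant of Lemma~\ref{lem:tile} is available too.
\end{lemma}
\begin{proof}
We split every self-overlapping phrase into $\Oh(\log m)$ non-overlapping ones and give each short phrase its own balanced grammar. Rytter's construction~\cite{Ryt03} appends a phrase using $\Oh(\log m)$ new nonterminals. We obtain a grammar of height $\Oh(\log m)$ with $\Ot(z)$ \emph{long} nonterminals, whose expansions are longer than $k$.

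Let $r=\Oh(k)$, with $r\ge k$, bound the distance between positions of $S$ compared in a query. For each long nonterminal $U\to VW$, we prepare $(Z,Z)$, where $Z$ is the part of $U$ within $\Oh(r)$ of the split. Every fragment of $S$ of length between $k+1$ and $\Oh(r)$ crosses the split of a long nonterminal, so it can be located in some $Z$. By Lemma~\ref{lem:tile}, we can cross any $\Oh(k)$ rows affected by $e'$ edits in $\Ot((e'+1)k)$ time.

If $|U|>2r$, we also store the matrix of the band $|y-x|\le r$ of $G(U,U)$ between rows $r$ and $|U|-r$. It is obtained in $\Ot(k^2)$ time from the matrices of $V$ and $W$ and the $\Oh(k)$ remaining rows.

In a query, the rows near edits form $\Oh(e+1)$ ranges of height $\Oh(k)$, and each edit affects $\Oh(1)$ of them. Every remaining range is a part of $G(S,S)$. It decomposes into $\Oh(\log m)$ stored matrices separated by ranges of height $\Oh(k)$. To build a matrix instead, we compute the matrices of all short ranges directly and multiply.
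\end{proof}

\begin{lemma}\label{lem:local}
Let $F$ be a fragment of a block and let $1\le y=\Oh(k)$. We can preprocess $F$ in $\Ot(|F|+k^2y)$ time so that, if $X,Y$ arise from $F$ by $\Oh(k)$ given edits, we can propagate through any band of width $d$ among the $\Oh(k)$ central diagonals of $G(X,Y)$ in $\Ot(d(k+|F|/y))$ time.
\end{lemma}
\begin{proof}
We may assume $y\le|F|$. After making its first $5k$ characters separate phrases, $F$ consists of $\Oh(k)$ local phrases with sources inside $F$. A \emph{window} is a length-$y$ fragment of $F$. A window inside a copied phrase has a copy at most $5k$ positions earlier. Following these copies from the window at $i$, we reach a window at some position $a(i)$ that touches a phrase boundary. One scan computes all values $a(i)$.

For each boundary, we pair its length-$2y$ neighborhood with $\Oh(k/y)$ fragments of length $2y$ that together contain all windows within distance $\Oh(k)$. Preparing all these pairs, in both orders, takes $\Ot(k\cdot(k/y)\cdot y^2)$ time.

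Consider windows at $i$ and $j$ with $|i-j|=\Oh(k)$ and, by symmetry, $a(i)\le a(j)$. Either $i<a(j)\le j$, or the chain of copies from $i$ passes within $5k$ of $a(j)$. In both cases, some $i'$ with $a(i')=a(i)$ is within $\Oh(k)$ of $a(j)$, and binary search finds it. This locates the two windows in a prepared pair. We now cut $X$ and $Y$ at all edits and after every $y$ characters, and apply Lemma~\ref{lem:tile}.
\end{proof}

\subsection{Sharing the Preprocessing}

\begin{proof}[Proof of Proposition~\ref{prop:few}]
For each interval, the Landau--Vishkin algorithm~\cite{LV89} finds a path $\caA$ as in Lemma~\ref{lem:anchor}, or discards the interval, in $\Oh(k^2)$ time after a common linear-time preprocessing. Splitting the intervals into $\Oh(1)$ batches, we may assume that these paths start at least $20k$ apart.

Let $g$ now count the surviving intervals. If $g=1$, set $s=m$. Otherwise, let $s=\Oh(m/g)$ be the smallest distance between two starts. Composing the two closest paths gives an alignment $\caB$ of a suffix of $P$ with a prefix of $P$. It has at most $2k$ edits, is defined on all positions after $s+k$, and moves each of them back by $s\pm2k$. Let $S=P(0\dd\min\{2s,m\}]$.

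\emph{Case 1: $s\le m/k$, or some block is longer than $4s$.}
If $s\le m/k$, then $S$ splits into $\Oh(1+m/k^2)$ phrases of length at most $k$, and $\caB$ splits the rest of $P$ into $\Oh(k)$ phrases. If a block is longer than $4s$, then it has LZ77 size $\Oh(k)$. The alignment $\caB$ describes everything before the block by $\Oh(k)$ characters and copies from the right, and everything after it by $\Oh(k)$ characters and copies from the left. Two applications of Fact~\ref{fct}(d) show that $P$ has LZ77 size $\Ot(k)$. Either way, Lemma~\ref{lem:grammar} preprocesses $P$ in $\Ot(m+k^3)$ time and solves each interval in $\Ot(k^2)$ time.

\emph{Case 2: $s>m/k$, and all blocks have length at most $4s$.}
We implement the propagations of Lemma~\ref{lem:anchor}. Split the block in question into $\Oh(1)$ fragments of length at most $s/2$. To each, apply $\caB$ repeatedly until the image lies in $S$. By induction, the successive images are disjoint and have length at most $s/2+2k<s-2k$. Hence, they encounter at most $2k$ edits altogether. There are $\Oh(m/s)=\Oh(k)$ applications, and composing them in a balanced tree takes $\Ot(k)$ time.

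Partition the final image into $\Oh(\log m)$ dyadic intervals of $S$, and partition the fragment accordingly. Consider a part $X$ mapped to an interval $J$, and a propagation of width $d$. If $|J|<s/k$, plain dynamic programming takes $\Oh(d(k+s/k))$ time. Otherwise, let $F_J$ be the first part ever mapped to $J$. We preprocess it once by Lemma~\ref{lem:local}, with $y=\lceil|J|k/s\rceil$. The part $X$ is within $4k$ known edits of $F_J$. Through $\caA$, the text fragment under the band is within $\Oh(k)$ known edits of $X$. So the propagation takes $\Ot(d(k+s/k))$ time here too.

For each power of two $\ell\ge s/k$, there are $\Oh(s/\ell)$ intervals $J$ of length $\ell$, and each costs $\Ot(\ell+k^3\ell/s)$ time to preprocess. The total is $\Ot(s+k^3)$. The propagations take $\Ot(g(k^2+s))=\Ot(gk^2+m)$ time.
\end{proof}

\section{Algorithm for Almost Periodic Patterns}\label{sec:per}

We now assume that $w$ is a metric and that $P$ is almost periodic, with a period $Q$ of length $q\le m/(128k)$. To find $Q$, cut $P$ into $5k$ nearly equal parts. Most of them are substrings of $Q^\infty$ of length at least $2q$, so a majority vote on their shortest periods gives $Q$ up to rotation.

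\subsection{Capping the Costs and Trimming the Text}\label{sec:cap}

Let $\dev(X)$ be the minimum weighted distance from $X$ to a substring of $Q^\infty$. For $m/2\le|X|\le2m$, we can test $\dev(X)\le10k$, and find an optimal alignment if so, in $\Ot(m+k^3)$ time. Indeed, any two alignments of $X$ into $Q^\infty$ with at most $10k$ edits match a common length-$q$ fragment exactly. By primitivity, they agree there up to a shift by a multiple of $q$. Thus, one unit-cost occurrence of $X$, found by Fact~\ref{fct}(a), gives a substring $Y$ of $Q^\infty$ from which an optimal one arises by trimming at most $r=\Oh(k)$ characters at each end. We apply Fact~\ref{fct}(c) to $\$^rX\$^r$ and $Y$, where every edit of the new symbol $\$$ costs $1$. Their distance is $2r+\dev(X)$.

The value $\dev(P)$ may be much larger than $k$. We therefore consider the capped metrics $\min\{w,\lambda\}$ for $\lambda=1,2,4,\ldots$. For $\lambda=1$ we have $\dev(P)<2k$, and each step at most doubles $\dev(P)$. We stop as soon as
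\begin{equation}\label{eq:cap}
\lambda>k\qquad\text{or}\qquad\dev(P)>2k.
\end{equation}
Until the last paragraph of this section, we work with this capped metric. It satisfies $\dev(P)\le4k$.

The text fragment of every occurrence contains $M=T(m/4\dd3m/4]$ and has deviation at most $5k$. If $\dev(M)>5k$, we stop. Otherwise, binary search finds the longest extension of $M$ to the left with deviation at most $5k$, and likewise to the right. The two alignments can be spliced at a length-$q$ fragment of $M$ that both match exactly. We replace $T$ by the union of the two extensions. No occurrence is lost, and now $\dev(T)\le10k$.

\subsection{Rails and Corridors}

Cut the optimal alignments of $P$ and $T$ at the boundaries between copies of $Q$. This gives \emph{cells} $P=P_0P_1\cdots P_{a+1}$ and $T=T_0T_1\cdots T_{a'+1}$. In each string, the first cell is aligned with a suffix of $Q$, the last with a prefix, and every other, \emph{full}, cell with $Q$. Let $\mu_i$ and $\nu_j$ be the costs spent on $P_i$ and $T_j$. For an interval $I$, write $P_I$ for the concatenation and $\mu(I)$ for the total cost, and likewise for $T$. A full cell of cost zero is \emph{clean}.

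By optimality, $\ed(P_I,Q^t)\ge\mu(I)$ for every range $I$ of full cells and every $t\ge0$. The same holds for $T$. In particular, full cells are non-empty, and the triangle inequality gives
\begin{equation}\label{eq:lower}
\ed(P_I,T_J)\ge|\mu(I)-\nu(J)|.
\end{equation}
For the same reason, if $I$ contains the first (last) cell of $P$, then aligning $P_I$ with a suffix (prefix) of $T_J$ costs at least $\mu(I)-\nu(J)$.

The \emph{node} $\nd{i,j}$ is the vertex $(|P_{[0\dd i]}|,|T_{[0\dd j]}|)$. The \emph{box} $(i,j)$ is the rectangle of $P_i$ and $T_j$, and it is clean if both cells are. \emph{Rail} $\ell$ is a path through the nodes $\nd{i,i+\ell}$, for $i\in[0\dd a]$, and on to the bottom row. It crosses box $(i,i+\ell)$ at cost at most $\mu_i+\nu_{i+\ell}$, and it stays within $\Oh(k)$ of the diagonal $\delta_\ell=\ell q+|T_0|-|P_0|$.

\begin{lemma}\label{lem:sync}
Let a path of cost $c$ align a fragment of $P_I$ with a fragment of $T_J$, where both fragments cover all cells of their range except possibly the first and the last. If the path follows the main diagonals of $N$ clean boxes, then
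\[
|I|\le N+c+\mu(I)+3\nu(J)+6\qquad\text{and}\qquad|J|\le|I|+c+\mu(I)+\nu(J)+2.
\]
\end{lemma}
\begin{proof}
All but $c+\mu(I)+2$ cells of $P_I$ equal $Q$ and are matched exactly, to disjoint fragments of $T$. A cell $T_j$ has length at most $q+\nu_j$, so it overlaps at most $\nu_j+2$ of these fragments. Thus, all but $3\nu(J)+4$ of them lie within clean cells, and by primitivity each of those coincides with a cell. The second bound follows from $(|J|-2)q-\nu(J)\le|I|q+\mu(I)+c$.
\end{proof}

In particular, a path of cost at most $14k$ follows a clean box within any $55k$ consecutive cells of $P$ that it crosses. Since $a\ge122k$, every occurrence visits a node.

Let $h=\lceil k/q\rceil$. \emph{Group} $b$ consists of the starts within $C_1k$ of $\delta_{bh}$. For a suitable constant $C_1$, the starts of all occurrences are covered by $\Oh(m/k)$ groups. The \emph{corridor} $H_b$ is the union of the boxes $(i,j)$ with $|j-i-bh|\le C_2h$. Every path that the algorithm needs to capture stays within $\Oh(k)$ diagonals of rail $bh$, with a constant independent of $C_2$. We choose $C_2$ so that such paths run between the extreme rails of $H_b$.

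Only $\Oh(1)$ relevant groups have a corridor that extends beyond the full cells of $T$. We pass these to Proposition~\ref{prop:few}. For any other group, let $f(u)$ be the distance from $u$ to the bottom row \emph{within $H_b$}. On rails, $f\le14k$. Below, $\eta>0$ is a sufficiently small constant chosen after $C_2$, and $C_3$ is a sufficiently large constant chosen after $\eta$.

\subsection{Bounding the Variation}

Let $\hat\mu$ be $\mu$ with $k$ added at indices $0$ and $a+1$. The \emph{load} of group $b$ is
\[
\chi_b=\log(2k)\sum_{i,j\,:\,|j-i-bh|\le C_3k}\hat\mu_i\nu_j\cdot\frac{h}{h+|j-i-bh|}.
\]
There are $\Oh(k^2)$ non-zero products, and each affects $\Oh(k)$ groups, so all loads can be computed in $\Oh(m+k^3)$ time. Summing the harmonic series gives $\sum_b\chi_b=\Ot(k^2)$.

For a node $u=\nd{i,j}$, let $\Phi(u)=\mu([0\dd i])+\nu([0\dd j])$ and $\hat f(u)=f(u)+\Phi(u)-\dev(P)$. Note that $\hat f$ is non-decreasing along every rail. Let $\gamma=\nu([0\dd a+bh])$.

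\begin{lemma}[Variation]\label{lem:var}
For each $i_0\in[0\dd a]$, the values $\hat f(\nd{i_0,i_0+\ell})$ over the rails $\ell$ of $H_b$ are at least $\gamma-\Oh(\chi_b)$, and their consecutive absolute differences sum to $\Oh(\chi_b)$.
\end{lemma}
\begin{proof}
Let $\nu^*$ be the cost of the text cells within $(C_2+56)k$ of index $a+bh$. The extra weight at index $a+1$ ensures $h\nu^*=\Oh(\chi_b)$. Following a rail shows that $\hat f\le\gamma+\nu^*$ everywhere. By the remark after~\eqref{eq:lower}, we have $\hat f(\nd{i,j})\ge\gamma-2\nu^*$ whenever $i\ge a-55k$.

For a real $\theta$, a \emph{valley} is a maximal interval of rails on which $\hat f<\theta$ at index $i_0$. The sum of differences is the integral, over $\theta$, of the number of adjacent pairs of rails with exactly one rail in a valley. Levels $\theta\ge\gamma-2\nu^*$ contribute $\Oh(h\nu^*)$. We construct sets $\Theta_\ell$ of total measure $\Oh(\chi_b)$ such that, for $\theta<\gamma-2\nu^*$, every valley contains a rail $\ell$ with $\theta\in\Theta_\ell$. This implies both claims.

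Let $C$ be a large constant. For every power of two $L=\Oh(k)$ and every node $\nd{i,j}$ of rail $\ell$ with $i\equiv i_0\pmod L$, let $\mu'$ and $\nu'$ be the costs of the cells within $CL$ of $i$ and $j$. We put into $\Theta_\ell$ the interval of length $C\mu'\nu'/L$ that starts at $\hat f(\nd{i,j})$. A pair of cells $(x,y)$ with $d=|y-x-bh|$ contributes at scale $L$ only if $d=\Oh(L+h)$, and then to $\Oh(\min\{L,h\})$ nodes. Its contribution per scale is therefore $\Oh(\mu_x\nu_yh/(h+d))$, so the total measure is $\Oh(\chi_b)$.

Now fix $\theta<\gamma-2\nu^*$ and a valley. Among the nodes on its rails with $\hat f<\theta$, choose $\nd{i,j}$ with $i$ maximal. Then $i_0\le i<a-55k$. Let $L=\Oh(k)$ be the least power of two such that
\begin{equation}\label{eq:scale}
\mu([i-R\dd i+R])+\nu([j-R\dd j+R])\le\eta R\qquad\text{for all }R\ge L.
\end{equation}
Go back along the same rail by fewer than $L$ cells to a node $u$ whose first index is congruent to $i_0$ modulo $L$. This index is at least $i_0$, and $\hat f(u)<\theta$.

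Follow a shortest path from $u$ until it has followed a clean box with first index greater than $i$. Let $v$ be the node at the end of this box. If the rail of $v$ is in the valley, put $x=z=z'=v$. Otherwise, the path has met a rail adjacent to the valley at some vertex $x$. Let $z$ and $z'$ be consecutive nodes of that rail around $x$, no earlier than the row of $u$. In both cases $\hat f(z)\ge\theta$, by the maximality of $i$ or by monotonicity along the adjacent rail.

Let $I$ and $J$ be the ranges of cells between $u$ and $z'$, and put $W=\mu(I)+\nu(J)=\Phi(z')-\Phi(u)$. Let $c$ be the cost of the path from $u$ to $x$. Let $\alpha$ and $\beta$ be the costs of the rail from $z$ to $x$ and from $x$ to $z'$. Then $f(u)=c+f(x)\ge c-\alpha+f(z)$ and $\alpha+\beta\le\Phi(z')-\Phi(z)$. Together with~\eqref{eq:lower}, this gives
\begin{equation}\label{eq:gain}
0<\theta-\hat f(u)\le W-(c+\beta)\le2\min\{\mu(I),\nu(J)\}.
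\end{equation}
Thus, the path from $u$ through $x$ to $z'$ costs less than $W$. It follows at most $L+2$ clean boxes, so Lemma~\ref{lem:sync} gives $|I|+|J|=\Oh(L+W)$. By~\eqref{eq:scale}, $W\le\eta(L+|I|+|J|)$, and hence $|I|+|J|=\Oh(L)$.

For the values $\mu',\nu'$ of $u$ at scale $L$, we obtain $0<\theta-\hat f(u)\le2\min\{\mu',\nu'\}$. Moreover, $\max\{\mu',\nu'\}=\Omega(L)$. This follows from the minimality of $L$ if $L>1$, and from $\mu'\ge1$ if $L=1$. So $\theta-\hat f(u)=\Oh(\mu'\nu'/L)$, as required.
\end{proof}

\begin{corollary}\label{cor:few}
If $\dev(P)>2k$ and an occurrence starts in group $b$, then $\chi_b=\Omega(k)$.
\end{corollary}
\begin{proof}
The occurrence visits a rail node $\nd{i,j}$ with $i\le55k$. Due to the extra weight at index $0$, the text cells it has passed by then cost $\Oh(\chi_b)$. So it has paid at least $\mu([0\dd i])-\Oh(\chi_b)$. By Lemma~\ref{lem:var} and $\nu([0\dd j])\le\gamma+\nu^*$, the rest costs at least $\mu((i\dd a+1])-\Oh(\chi_b)$. Hence, $k\ge\dev(P)-\Oh(\chi_b)$.
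\end{proof}

\subsection{Quiet Checkpoints}

\emph{Slab} $s$ of either string consists of the cells with indices in $((s-1)h\dd sh]$. \emph{Checkpoint} $s$ is the row of the nodes $\nd{sh,\cdot}$. An index is \emph{$P$-hot} if it lies in an interval $U$ of integers whose slabs have total $\hat\mu$-weight greater than $\eta|U|$. We define \emph{$T$-hot} indices in the same way, using $\nu$. A minimal cover by such intervals covers each index at most twice, so there are $\Oh(k)$ hot indices.

In group $b$, checkpoint $s$ is \emph{quiet} if $s$ is not $P$-hot and $s+b$ is not $T$-hot. A quiet checkpoint is $\Omega(k/\eta)$ slabs away from both ends of $P$. For every box of $H_b$ adjacent to it, all cells within $h/(2\eta)$ of that box are clean. Consequently, whenever $I\times J$ contains such a box,
\begin{equation}\label{eq:quiet}
\mu(I)+\nu(J)\le2\eta(|I|+|J|).
\end{equation}
Let $\sigma=\|Q\|\ge q$. Two adjacent rails are \emph{steep} at a quiet checkpoint if the values of $f$ at their nodes differ by at least $\sigma/2$. Since $\Phi$ is constant on these nodes, Lemma~\ref{lem:var} bounds the number of steep pairs by $C_4\chi_b/\sigma$ for a constant $C_4$.

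\begin{lemma}\label{lem:steep}
Let $\pi$ be a shortest path of cost at most $14k$ in $H_b$, from a top-row vertex or a rail node to the bottom row. At every later quiet checkpoint, $\pi$ visits a rail node or passes between a steep pair of rails.
\end{lemma}
\begin{proof}
Suppose that $\pi$ visits no rail node there. Let $u$ be its last vertex on a rail before the checkpoint, and $v$ the first one after it. Both exist by Lemma~\ref{lem:sync}. Let $c$ be the cost of $\pi$ from $u$ to $v$. Let $W$ be the total cost of the cells of $P$ and $T$ spanned by this subpath, with a margin of two cells.

The subpath follows no clean box. By Lemma~\ref{lem:sync} and~\eqref{eq:quiet}, $W=\Oh(\eta(1+c+W))$, so $W\le(1+c)/20$. If $c=0$, then $W=0$ and the subpath could not leave its rail. Thus, $c\ge1$ and $W\le c/10$. If $u$ and $v$ were on one rail, that rail would join them at cost at most $W<c$. So the subpath runs between two adjacent rails, from one to the other.

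Let $p$ and $p'$ be the checkpoint nodes on the rails of $u$ and $v$. Their mass offsets differ by $\sigma$, so $\sigma\le c+2W\le1.2c$. Finally,
\[
f(p)\ge f(u)-W=c+f(v)-W\ge f(p')+c-2W\ge f(p')+\sigma/2.\qedhere
\]
\end{proof}

Call group $b$ \emph{calm} if $C_4\chi_b<\sigma$ or $\sigma q\le k$.

\begin{lemma}\label{lem:calm}
In a calm group, every start of an occurrence has an optimal occurrence that visits a rail node at each quiet checkpoint.
\end{lemma}
\begin{proof}
If $C_4\chi_b<\sigma$, there are no steep pairs, and Lemma~\ref{lem:steep} applies. Otherwise, $h\ge\sigma$. By cancellation, some optimal occurrence takes a zero-cost edge whenever one is available. Consider the $h/(2\eta)$ clean cells of $P$ before a quiet checkpoint. If the occurrence touched no rail there, it would stay between two adjacent rails and pay $\Omega(\sigma/\eta)$ by Lemma~\ref{lem:sync}. Moving right to a rail, following it, and moving down to rejoin the occurrence costs at most $2\sigma$, which is cheaper. So the occurrence touches a rail, and it then follows that rail to the checkpoint.
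\end{proof}

\subsection{Main Algorithm}

We process each group from the bottom row upwards, keeping values at $\Oh(k)$ \emph{portals} per checkpoint. If $q\le k$, the portals are the vertices between the extreme rails, and we use exact distances within $H_b$. If $q>k$, they are the vertices within $C_2k$ of the node on rail $bh$, and any propagation suffices. The top and bottom rows get $\Oh(k)$ portals too, positioned relative to the nearest node of rail $bh$. A \emph{step} moves the values across one slab $s$ of $P$. It involves only the slabs $s+b\pm\Oh(1)$ of $T$.

\paragraph*{Preprocessing}
We apply Lemma~\ref{lem:grammar} to a prefix of $Q^\infty$ of length $\Oh(m)$. It has $\Oh(1+q/k)$ phrases, so this takes $\Ot(m+k^2)$ time. The \emph{$T$-clean version} of a step replaces all text cells by $Q$, and it depends only on $s$. The \emph{$P$-clean version} replaces the pattern slab by $Q^h$, and it depends only on $s+b$.

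In each of these two sequences, all but $\Oh(k)$ steps have the same Monge matrix. We build all the matrices, directly if $q\le k$ and by Lemma~\ref{lem:grammar} otherwise. We store their products over all dyadic ranges, of which only $\Ot(k)$ are distinct. We also store the product across each maximal interval of hot indices, between the two checkpoints that enclose it. All this takes $\Ot(k^3)$ time. Afterwards, either version of any range of steps can be applied in $\Ot(k)$ time.

\paragraph*{Mixed segments}
The quiet checkpoints cut a group into \emph{segments}. Merging the two lists of hot indices describes them in $\Oh(k)$ time. A segment between two quiet checkpoints is \emph{pure} if none of its inner checkpoints $s$ has $s+b$ $T$-hot, or none has $s$ $P$-hot. All its steps then equal their $T$-clean versions, or all equal their $P$-clean versions. The other segments, including the first and the last, are \emph{mixed}. A \emph{run} is a maximal sequence of pure segments.

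Let $N_b$ count the pairs of a $P$-hot index $s$ and a $T$-hot index $s'$ with $|s'-s-b|\le1$. Then $\sum_bN_b=\Oh(k^2)$. Every inner checkpoint of a mixed segment is hot in at least one sense. Each checkpoint that is hot in both senses, and each change of sense, yields such a pair. Hence, there are $\Oh(N_b+1)$ runs. The mixed segments split into $\Oh(N_b+1)$ ranges that equal one of their clean versions, and $\Oh(N_b+1)$ further steps.

We perform a further step by Lemma~\ref{lem:grammar} in $\Ot((e+1)k)$ time, where $e$ counts the edits in its slabs. Each of the $\Oh(k^2)$ pairs of non-clean slabs meets in $\Oh(1)$ groups, so these values $e$ sum to $\Oh(k^2)$. Altogether, mixed segments take $\Ot(m+k^3)$ time.

\paragraph*{Runs in calm groups}
Consider a run from checkpoint $s$ to checkpoint $s'$. If $s'-s\le2C_2$, we perform its steps one at a time. Otherwise, we proceed in two passes, each taking $\Ot(k)$ time:
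\begin{enumerate}
\item Keep only the values at rail nodes, and apply the $P$-clean version of the whole run.
\item Put the resulting node values back at checkpoint $s'$, on the same rails. Apply the $T$-clean version of the run, and keep only the node values.
\end{enumerate}
Let $I=(sh\dd s'h]$ and $N=|I|$. Going from rail $\ell$ through rail $\ell''$ to rail $\ell'$ is charged at least
\[
\ed\bigl(P_I,Q^{N+\ell''-\ell}\bigr)+\ed\bigl(Q^N,T_{(sh+\ell''\dd s'h+\ell']}\bigr).
\]
The text is clean around checkpoint $s$. By cancellation, the second term equals $\ed(Q^{N+\ell''-\ell},T_J)$ for $J=(sh+\ell\dd s'h+\ell']$. So the sum is at least $\ed(P_I,T_J)$, and we never underestimate a distance.

Conversely, take an occurrence from Lemma~\ref{lem:calm} that enters the run on rail $\ell$ and leaves on rail $\ell'$. The absolute changes of rail in its segments sum to $\Oh(k/q)$. In the $T$-clean version, start on rail $\ell$, repeat the moves of the occurrence in the segments where $T$ is clean, and follow a rail for free elsewhere. This ends on some rail $\ell''$. In the $P$-clean version, start on rail $\ell''$, make the remaining changes of rail in their own segments, and follow a rail for free elsewhere.

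The latter changes now start on different rails, which moves $t=\Oh(h)$ clean text cells from one end of a segment to the other. Their cost is unaffected, because cancellation gives
\[
\ed(Q^r,Q^tV)=\ed(Q^{r+t},Q^tVQ^t)=\ed(Q^r,VQ^t).
\]
The two paths together cost no more than the occurrence does in the run, and they stay within $\Oh(k)$ diagonals of rail $bh$. Thus, the optimum is preserved. All runs of calm groups take $\Ot(m+k^3)$ time.

\paragraph*{Runs in the remaining groups}
A group that is not calm has $\chi_b=\Omega(\sigma)$ and $h\le\sigma+1$. If $q>k$, then $\sigma>k$, so there are only $\Ot(k)$ such groups, and Proposition~\ref{prop:few} solves them.

Suppose that $q\le k$. We cross each pure segment that has a hot checkpoint using its stored matrix, and each stretch of fully clean steps using $\Oh(\log m)$ stored powers. This gives $\Ot(k)$ matrices per group, separated by quiet checkpoints. For each matrix, we first compute the values at the $\Oh(h)$ rail nodes. We then compute the values at the portals between steep pairs, and discard all other portals. Both computations multiply a Monge submatrix by the values kept at the previous checkpoint.

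By induction and Lemma~\ref{lem:steep}, no shortest path from a rail node is lost. Hence, the node values equal $f$, and steep pairs are identified correctly. By the same lemma, no optimal occurrence is lost. We keep $\Oh(h+q\chi_b/\sigma)=\Oh(\chi_b)$ portals at a time. Apart from $\Oh(k)$ time to enter each run, the total time is $\sum_b\Ot(k\chi_b)=\Ot(k^3)$.

\paragraph*{Removing the cap}
If $\lambda>k$ in~\eqref{eq:cap}, the capped metric has the same occurrences and costs as $w$, and we are done. Otherwise, $\dev(P)>2k$. Every occurrence under $w$ is also one under the capped metric. By Corollary~\ref{cor:few}, it starts in one of the $\Ot(k)$ groups of load $\Omega(k)$, or in one of the $\Oh(1)$ groups near the ends of $T$. We apply Proposition~\ref{prop:few} to these groups with the original metric $w$. This completes the proof of Theorem~\ref{thm:main}.

\section{Lower Bounds}

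Let $\psi$ be a formula with $s$ leaves, $v\le s$ variables, and negations only at the leaves. Let $g$ and $d$ be powers of two with $g^3d^2\ge2^v$. We split the variables so that an assignment is a tuple
\[
(i,j,r,z)\in[1\dd g]\times[1\dd g]\times[1\dd d]\times[1\dd gd].
\]
We also allow $i=0$ and $j=0$, as second names for the partial assignments numbered $g$.

\subsection{From Formulas to Embeddings}

We first draw $\psi$ in an $\Oh(s)\times\Oh(s)$ grid whose edges point down and right and are \emph{open} or \emph{closed}. A leaf is one vertical edge, open if its literal is true. For a conjunction, we glue the two drawings corner to corner. For a disjunction, we put them side by side between two fully open rows, and attach their top-left and bottom-right corners to these rows by open vertical paths. All other edges are closed. An open path joins the top-left and bottom-right corners exactly when $\psi$ is true.

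For fixed $i,j$, we stack $d$ stages, with fully open rows above, between, and below them. Stage $r$ contains the drawings for all $(i,j,r,z)$, attached as in a disjunction. Open edges cost $0$ and closed edges cost $d$. We add a leftmost and a rightmost column, each costing $1$ per stage. A top-to-bottom path of cost less than $d$ exists if and only if some $(i,j,r,z)$ satisfies $\psi$.

This grid has $H=\Oh(ds)$ layers of vertical edges and $D=\Oh(gds)$ columns, both numbered from $0$. Horizontal costs do not depend on $i$ or $j$. The vertical edge in layer $t$ and column $o$ costs $\alpha_i(t,o)+\beta_j(t,o)$, for functions $\alpha_i,\beta_j$ with values in $[0\dd d]$.

Subdivide each layer into $g$ layers, giving all new horizontal edges cost $d$. Let $\phi_p(o)$ be the cost of the horizontal edges in row $p$ to the left of column $o$. Then $\phi_0=\phi_{Hg}=0$, and we set $\phi_{Hg+1}=0$.

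Let $X_i$ have positions $[0\dd Hg]$, and let $Y_j$ have positions $[0\dd Hg+D)$. The two kinds of strings use disjoint alphabets. Each symbol records its position. If the position is divisible by $g$, the symbol is also \emph{tagged} with $i$ or $j$, respectively. Let $e_X,e_Y=\Oh(ds)$ be the numbers of tagged positions. For $0\le o<D$, define
\[
\tau(X_i[p],Y_j[p+o])=[g\mid p]\,\alpha_i(\lfloor p/g\rfloor,o)+[g\mid p+o]\,\beta_j(\lfloor p/g\rfloor,o)+\phi_p(o)-\phi_{p+1}(o)+dD,
\]
where brackets denote indicators and $\alpha_i=\beta_j=0$ in layer $H$. This depends only on the two symbols. We set $\tau=0$ for all other pairs. With $\Theta=|X_0|dD+d-1$, we have $0\le\tau\le\Theta$.

\begin{lemma}\label{lem:embed}
There is an increasing map from the positions of $X_i$ to those of $Y_j$ with total $\tau$-value at most $\Theta$ if and only if some $(i,j,r,z)$ satisfies $\psi$.
\end{lemma}
\begin{proof}
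Such a map is $p\mapsto p+o_p$ with $0\le o_0\le\dots\le o_{Hg}<D$. It describes a path in the subdivided grid. The $\phi$-terms add up to the horizontal cost of this path, and the terms $dD$ add up to $|X_0|dD$. Changing columns inside an original layer costs at least $d$. If the path stays in column $o$ throughout layer $t$, then each indicator equals $1$ exactly once there, so the path pays $\alpha_i(t,o)+\beta_j(t,o)$.
\end{proof}

\subsection{From Embeddings to Pattern Matching}

\paragraph*{The metric}
Distinct $X$-symbols are at distance $1$, and so are distinct $Y$-symbols. For an $X$-symbol $x$ and a $Y$-symbol $y$, we set
\[
w(x,\varepsilon)=1,\qquad w(y,\varepsilon)=2,\qquad w(x,y)=1+\tau(x,y)/(2\Theta).
\]
Let $B=|X_0|+2|Y_0|+(g-1)e_X+(4g-1)e_Y+\frac12$ and $c=\lceil B/g\rceil+2$. We add four \emph{markers} $\mathtt0,\mathtt1,\mathtt2,\ast$, at distance $c$ from each other and from all previous points. Finally, we add a separator $\#$ at distance $4gc$ from everything. This is a metric: the first distances lie in $[1,2]$, and every triangle with a later point has two equal longest sides.

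\paragraph*{The strings}
Fix $L\ge30g$. Both strings are sequences of cells, with $\#$ between consecutive cells and at both ends. The pattern has $2L+g$ cells, and cell $t$ is
\[
\begin{cases}
(t\bmod3)\,X_0Y_0&\text{if }t\le L,\\
\ast\,X_{t-L}Y_0&\text{if }L<t\le L+g,\\
((t+1)\bmod3)\,X_0Y_0&\text{if }t>L+g.
\end{cases}
\]
The text has $2L+14g$ cells, and cell $u$ is $(u\bmod3)\,X_0Y_{j(u)}$. On the $4g$ \emph{central} cells, $j(u)$ runs through $1,\ldots,g$, taking each value four times in a row. Elsewhere, $j(u)=0$. Note that $n\le2m$. A cell together with one separator has mass $\sigma=4gc+c+|X_0|+2|Y_0|$. We set
\[
k=\sigma+gc+(g-1)e_X+(4g-1)e_Y+\tfrac12\le7gc=\Oh(gds).
\]
Doubling $k$ and all costs makes the threshold an integer.

\begin{lemma}
The pattern has an occurrence if and only if $\psi$ is satisfiable.
\end{lemma}
\begin{proof}
Suppose that $(i,j,r,z)$ satisfies $\psi$. Among the first three central cells containing $Y_j$, choose $u\equiv L+i\pmod3$. Align pattern cell $L+i$ with text cells $u$ and $u+1$ as follows. Substitute the marker, embed $X_i$ into the first $Y_j$ by Lemma~\ref{lem:embed}, align $Y_0$ with the second $Y_j$, and insert everything else. This costs at most $\sigma+c+e_Y+\frac12$. Align all other cells one to one, using substitutions only. The numeric markers match, so these cells cost $(g-1)(c+e_X)+(4g-2)e_Y$. The total is at most $k$.

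Conversely, consider an occurrence. Since $k<8gc$, at most one edit involves $\#$. So the index shift between matched separators changes at most once, by $\pm1$. All but at most two pattern cells are \emph{regular}, meaning that they are aligned with a single text cell between matched separators. Among the first $L$ cells, at least $14g$ regular ones share a shift. This shift is $0$ modulo $3$, or else their markers would cost $14gc>k$. Likewise, the last $L$ cells use a shift that is $1$ modulo $3$. Hence, the shift increases by $1$. One \emph{skipping} cell of $P$ is aligned with two text cells, and all others are regular. Since $L\ge30g$, the occurrence covers all central cells.

In regular cells, charge each pattern symbol the cost of its edit. In the skipping cell, charge a symbol $a$ with image $b$ the amount $w(a,b)+\|a\|-\|b\|\ge0$, where $b=\varepsilon$ for a deletion. The skipping cell costs exactly $\sigma$ plus its charges, so all charges sum to at most $k-\sigma$. The following charges are unavoidable.
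\begin{itemize}
\item Each of the $g$ symbols $\ast$ is charged at least $c$.
\item At least $4g-1$ pattern cells are aligned only with central cells. Their tagged $Y$-symbols cannot be matched, and each is charged at least $1$.
\item In each regular cell containing $\ast$, all $e_X$ tagged $X$-symbols are charged at least $1$.
\end{itemize}
At most $\frac12$ is left over. Therefore, the skipping cell contains $\ast$ and some $X_i$ with $i\ge1$. None of its $X$- or $Y$-symbols is deleted, since that would be charged $2$ or $4$. The symbols of $X_i$ are charged at most $\frac12$ in total.

An $X$-symbol is charged less than $1$ only if it is matched or mapped to a $Y$-symbol, and in the latter case its charge is $\tau/(2\Theta)$. The first and last symbols of $X_i$ do not occur in $T$, so both are mapped to $Y$-symbols. At least $|Y_0|$ symbols of the two text cells follow these images. Thus, both images lie in the $Y$-string of the first text cell. All of $X_i$ is embedded there with total $\tau$-value at most $\Theta$, and Lemma~\ref{lem:embed} shows that $\psi$ is satisfiable.
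\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $e=\min\{3\kappa,1+\kappa\}>1$ and $M=2^{v/e}$. If $\kappa\le\frac12$, take $g=M^\kappa$ and $d=1$. Otherwise, take $g=M^{1-\kappa}$ and $d=M^{2\kappa-1}$. After rounding up to powers of two, we have $g^3d^2\ge2^v$, $gd=\Oh(M^\kappa)$, and $g^2d=\Oh(M)$. Choose the least $L\ge30g$ for which the doubled threshold is at most $m^\kappa$. Each cell has length $\Oh(gds)$, so $m\le Ms^{\Oh(1)}$.

The strings can be written in $Ms^{\Oh(1)}$ time. The grid repeats one drawing of $\psi$, so each value of $w$ can be computed in $s^{\Oh(1)}$ time, and it has $\Oh(\log m)$ bits. The assumed algorithm therefore decides satisfiability in $(M+M^{e-\epsilon})s^{\Oh(1)}=2^{(1-\epsilon')v}s^{\Oh(1)}$ time.
\end{proof}

\end{document}
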